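# Nuclearity in the Kasparov Category: a converse to Skandalis' theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Skandalis showed that the Universal Coefficient Theorem (UCT) can fail for a separable $C^*$-algebra $A$ by comparing the $K$-theory of maximal and minimal tensor products. We prove a converse. If $K_*(B\otimes_{\max}A)\to K_*(B\otimes_{\min}A)$ is injective for every separable $B$, then $A$ is $E$-equivalent to a nuclear $C^*$-algebra. A slight change of tensor norm makes the condition necessary as well. It follows that $A$ is $KK$-equivalent to a nuclear $C^*$-algebra exactly when these maps are injective and $KK(A,-)$ is half-exact. The UCT problem for nuclear algebras is therefore the question whether Skandalis' two obstructions are the only obstructions to the UCT.

## Introduction

The structure theory of the Kasparov groups rests on the UCT, whose range of validity is still unknown. For a separable $C^*$-algebra $A$ the situation is as follows.

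1. If $A$ satisfies the UCT, then the closure of zero $Z_*(A,B)$ in $KK_*(A,B)$ is $\operatorname{Pext}^1_{\mathbb Z}(K_*(A),K_*(B))$. Schochet [20, Theorem 3.3] proved this for nuclear $A$, and Dadarlat [9] removed that hypothesis.

2. The UCT holds for $A$ if and only if $A$ is $KK$-equivalent to a commutative algebra [18], [22]. The UCT problem asks whether this is true of every nuclear $A$; see [19].

3. Skandalis [22] showed that if $A$ is $KK$-equivalent to a nuclear algebra, or more generally is $K$-nuclear, then $KK(A,-)$ is half-exact and the map
$$K_*(B\otimes_{\max}A)\longrightarrow K_*(B\otimes_{\min}A)\tag{$*$}$$
is bijective for all separable $B$. Both conclusions fail for some non-nuclear algebras [22], [23], and so does the UCT.

The purpose of this paper is to prove the converse of (3). The main results are these.

> *If $(*)$ is injective for every separable $B$, then $A$ is $E$-equivalent to a nuclear $C^*$-algebra* (Theorem 5.3).
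>
> *The algebra $A$ is $KK$-equivalent to a nuclear $C^*$-algebra if and only if $(*)$ is injective for every separable $B$ and $KK(A,-)$ is half-exact* (Theorem 6.1).

They are $K$-theoretic counterparts of the classical theorem that uniqueness of tensor norms forces an approximation property. We do not solve the UCT problem. We show that any failure of the UCT which Skandalis' obstructions do not explain yields a nuclear counterexample.

Section 1 collects the known results that we use. It also introduces a tensor norm $\nu$ which lies between the minimal and maximal norms and is exact in $A$.

Section 2 attaches to a possibly non-selfadjoint subalgebra of a $C^*$-algebra a $C^*$-algebra with the same $K$-theory. The construction is compatible with maximal tensor products.

Section 3 uses this to strengthen the hypothesis on $(*)$. For a subalgebra $\mathcal P\subseteq B$, the $K$-theory of the closure of $\mathcal P\odot A$ in $B\otimes_{\max}A$ turns out not to change when $B$ is enlarged.

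Section 4 converts that statement about $K$-groups into a homotopy. A finite tuple in $SA\otimes\mathcal K$ is encoded as a $K_1$-class, the class is lifted to a larger tensor norm, and the lift is decoded as a new tuple.

Section 5 applies these homotopies to the connecting maps of an inductive system for $SA\otimes\mathcal K$. The deformed system has a nuclear limit.

Section 6 contains the consequences for $KK$-theory, the UCT and the fine structure subgroup.

Throughout, $A$ is separable. Other algebras are separable only when we say so. We write $\odot$ for the algebraic tensor product and $D^+$ for $D$ with a new unit adjoined. We put $SA=C_0((0,1),A)$ and $CA=C_0((0,1],A)$. The $K$-theory of a Banach algebra is topological $K$-theory. Linear maps act on matrices entrywise, and $y\gg0$ means that $y$ is positive and invertible.

Note: several ingredients adapt older ideas. Theorem 2.3 is in the spirit of the Arens–Royden theorem. The algebra appearing in it is a relative version of Blecher's maximal $C^*$-cover [4] and of the Kirchberg–Wassermann algebra of an operator system [14]. Its proof combines linearization, as in [1] and [11], with the argument of the Ostrowski–Schneider inertia theorem [17]. Lemma 4.1 is a $C^*$-algebraic form of a scaling theorem from robust control [16], [21]. For $K$-theoretic versions of exactness, see Uuye [24].

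## 1. Facts about tensor products

This section fixes notation and records the theorems that we quote. The maximal tensor product is exact and is functorial for completely positive contractions [5, Chapter 3]. It commutes with inductive limits, whether or not the connecting maps are injective. We use these facts freely.

Let $\mathcal P$ be a closed subalgebra of a $C^*$-algebra $B$, not necessarily selfadjoint. For a $C^*$-algebra $D$ we write
$$[\mathcal P\odot D]_B$$
for the closure of $\mathcal P\odot D$ in $B\otimes_{\max}D$.

**Definition 1.1.** For a faithful representation $B\subseteq\mathcal B(H)$, put $B\otimes_\nu D=[B\odot D]_{\mathcal B(H)}$.

By Arveson's theorem, every representation of $B$ extends to a completely positive contraction on $\mathcal B(H)$. Hence $\nu$ is independent of the chosen representation and is functorial in both variables. Clearly $\min\le\nu\le\max$.

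**Theorem 1.2** (Kirchberg [13]). *If $D$ has the local lifting property, for instance if $D$ is projective, then $\nu=\min$ on $B\odot D$ for every $B$.*

**Theorem 1.3** (Effros–Lance [10], Connes, Choi–Effros). *If $\nu=\max$ on $B\odot N$ for every $B$, then $N$ is nuclear.*

Indeed, let $B$ be the commutant of $N$ in its universal representation on $H$. By [5, Proposition 3.6.5] there is a conditional expectation from $\mathcal B(H)$ onto $B$. So $N^{**}$ is injective, and $N$ is nuclear by [5, §9.3].

**Theorem 1.4** (Loring–Shulman [15]). *The cone over a separable $C^*$-algebra is the limit of an inductive sequence of separable projective $C^*$-algebras.*

**Theorem 1.5** (Blackadar [2, §4], Dadarlat [8]). *Two inductive sequences of separable $C^*$-algebras with the same terms and homotopic connecting maps have shape equivalent limits. Shape equivalent separable $C^*$-algebras are $E$-equivalent.*

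**Theorem 1.6** (Higson [12], Connes–Higson [6]; see [3, §25.6]). *Every homotopy invariant, stable, half-exact functor from separable $C^*$-algebras to abelian groups factors through $E$-theory. If $KK(A,-)$ is half-exact, as it is for nuclear $A$, then $KK(A,B)\to E(A,B)$ is bijective for all separable $B$.*

We shall use the Hahn–Banach theorem twice, in the following form.

**Lemma 1.7.** *Let $\mathcal C$ be a convex cone of selfadjoint elements in a unital $C^*$-algebra. Either $\mathcal C$ contains an element $y\gg0$, or some state is nonpositive on $\mathcal C$.*

*Proof.* If $\mathcal C$ misses the open convex cone $\{y: y\gg0\}$, some real functional is nonpositive on $\mathcal C$ and strictly positive on that cone. This functional is a positive multiple of a state. ∎

## 2. A $C^*$-model for a subalgebra

In this section $B$ is a unital $C^*$-algebra and $\mathcal P\subseteq B$ is a closed subalgebra containing the unit. We construct a $C^*$-algebra with the same $K$-theory as $\mathcal P$.

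**Definition 2.1.** A unital completely positive map $\varphi$ from $B$ to a $C^*$-algebra is *admissible* if $\varphi(a^*a)=\varphi(a)^*\varphi(a)$ for all $a\in\mathcal P$. An admissible map $\Phi:B\to U$ is *universal* if its image generates $U$ and every admissible map has the form $\theta\Phi$ for a unital $*$-homomorphism $\theta$.

In a Stinespring dilation $\varphi=V^*\pi(\cdot)V$, admissibility says that $\pi(a)V=V\varphi(a)$ for $a\in\mathcal P$. Thus the admissible maps are the compressions of representations of $B$ to $\mathcal P$-invariant subspaces. They satisfy
$$\varphi(ba)=\varphi(b)\varphi(a)\qquad(b\in M_n(B),\ a\in M_n(\mathcal P)).$$
In particular, they restrict to homomorphisms on $\mathcal P$.

The usual direct sum construction gives a universal map $\Phi:B\to U$. It is injective because the identity of $B$ is admissible. If $B$ is separable, so is $U$.

**Lemma 2.2.**

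1. *If $b\in M_n(B)$ and $\Phi(b)$ is invertible, then $\operatorname{Re}(ba)\gg0$ for some $a\in M_n(\mathcal P)$.*
2. *If $b\in M_n(\mathcal P)$ and $\Phi(b)$ is invertible, then $b$ is invertible in $M_n(\mathcal P)$.*

*Proof.* Suppose that (1) fails. Since $M_n(\mathcal P)$ is a complex subspace, Lemma 1.7 gives a state $\omega$ of $M_n(B)$ with $\omega(ba)=0$ for all $a\in M_n(\mathcal P)$. Realize $\omega$ by a unit vector $\zeta=(\zeta_1,\dots,\zeta_n)\in H^n$, where $\pi$ is a unital representation of $B$ on $H$.

Let $H_0$ be the closure of $\sum_j\pi(\mathcal P)\zeta_j$, and let $\varphi$ be the compression of $\pi$ to $H_0$. Then $\varphi$ is admissible, so $\varphi(b)$ is invertible on $H_0^n$. The vectors $\pi(a)\zeta$ with $a\in M_n(\mathcal P)$ are dense in $H_0^n$. Hence $\zeta\in H_0^n$ is orthogonal to the range of $\varphi(b)$, a contradiction.

For (2), take $a$ as in (1). Then $\|1-\varepsilon ba\|<1$ for small $\varepsilon>0$, so $b$ has a right inverse in $M_n(\mathcal P)$. It is also a left inverse, because $\Phi(b)$ is invertible and $\Phi$ is an injective homomorphism on $M_n(\mathcal P)$. ∎

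**Theorem 2.3.** *Let $B_0$ be a $C^*$-algebra with $\mathcal P\subseteq B_0\subseteq B$, and let $U_0\subseteq U$ be the $C^*$-algebra generated by $\Phi(B_0)$. Then $\Phi_*:K_0(\mathcal P)\to K_0(U_0)$ is an isomorphism.*

*Proof.* If the spectrum of an element $a$ of a Banach algebra misses the imaginary axis, let $\chi(a)$ be its Riesz idempotent for the right half-plane.

Call a selfadjoint $h\in M_n(B_0)$ *regular* if $\Phi(h)$ is invertible. For such an $h$, choose $a\in M_n(\mathcal P)$ with $\operatorname{Re}(ha)\gg0$. For $s\in[0,1]$ and $\lambda\in\mathbb R$,
$$\operatorname{Re}\Big(\Phi(h)\big((1-s)\Phi(a)+s\Phi(h)-i\lambda\big)\Big)=(1-s)\Phi(\operatorname{Re}(ha))+s\Phi(h)^2\gg0 .$$
So the spectrum of $(1-s)\Phi(a)+s\Phi(h)$ misses the imaginary axis. By Lemma 2.2(2), so does the spectrum of $a$ in $M_n(\mathcal P)$. We obtain a class
$$\kappa(h)=[\chi(a)]\in K_0(\mathcal P)\qquad\text{with}\qquad\Phi_*\kappa(h)=[\chi(\Phi(h))].$$

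The possible choices of $a$ form a convex set, so $\kappa(h)$ is well defined. It is additive on direct sums. It is locally constant in $h$, because one choice of $a$ serves for all nearby $h$.

For an idempotent $p\in M_n(\mathcal P)$ put $h_p=p+p^*-1$. Then
$$h_p(2p-1)=p^*p+(1-p)^*(1-p)\gg0 .$$
Hence $h_p$ is regular and $\kappa(h_p)=[p]$.

Next we linearize. Let $z=\Phi(b_1)\cdots\Phi(b_m)$, where $b_j\in M_n(B_0)$ and $m\ge2$. Let $T$ be the block matrix of size $m-1$ with $1$ on the diagonal, $-b_2,\dots,-b_{m-1}$ just above it, and zeros elsewhere. Put $u=(b_1,0,\dots,0)$ and $w=(0,\dots,0,b_m)^t$. Then
$$z=\Phi(u)\Phi(T)^{-1}\Phi(w).$$
A finite sum $z$ of such products has the same form: concatenate the rows $u$, concatenate the columns $w$, and take the direct sum of the matrices $T$. These sums are dense in $M_n(U_0)$.

For selfadjoint $h\in M_n(B_0)$ put
$$h'=\begin{pmatrix}h&u&w^*\\u^*&0&-T^*\\w&-T&0\end{pmatrix},\qquad\Delta=\begin{pmatrix}0&-1\\-1&0\end{pmatrix}.$$
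Taking a Schur complement gives
$$\Phi(h')=c^*\big((\Phi(h)+z+z^*)\oplus\Delta\big)c,$$
where $c$ is a product of unipotent matrices over $U_0$. In particular, $c$ is connected to $1$ through invertibles. So if $y=\Phi(h)+z+z^*$ is invertible, then $h'$ is regular and
$$\Phi_*\kappa(h')=[\chi(y)]+[\chi(\Delta)].$$
For any projection $P\in M_n(U_0)$ we can choose such a $y$ close to $2P-1$. Since $\Delta$ is scalar, $\Phi_*$ is onto.

Now suppose that $p$ and $q$ are idempotents over $\mathcal P$ with $\Phi_*[p]=\Phi_*[q]$. After stabilizing, there is a path of idempotents $P(s)\in M_n(U_0)$ from $\Phi(p)$ to $\Phi(q)$. The invertible selfadjoint elements $P(s)+P(s)^*-1$ join $\Phi(h_p)$ to $\Phi(h_q)$. Approximate this path uniformly by a path of invertibles
$$\Phi\big((1-s)h_p+sh_q\big)+\sum_jg_j(s)(z_j+z_j^*).$$
Here each $z_j$ is a product of $m$ factors as above, and each $g_j\ge0$ is continuous and vanishes at $0$ and $1$.

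Multiply every factor of $z_j$ by $g_j(s)^{1/m}$ and linearize. The result is a path of regular elements from $h_p\oplus\Delta$ to $h_q\oplus\Delta$. Applying $\kappa$ gives $[p]=[q]$. ∎

**Corollary 2.4.** *In the situation of Theorem 2.3, the map*
$$\Phi\otimes\mathrm{id}:[\mathcal P\odot D]_B\longrightarrow[U_0\odot D]_U$$
*induces an isomorphism on $K_*$ for every $C^*$-algebra $D$.*

*Proof.* First let $D$ be unital. The map $\Phi\otimes\mathrm{id}:B\otimes_{\max}D\to U\otimes_{\max}D$ is admissible for $[\mathcal P\odot D]_B$. We claim that it is universal.

Let $\psi$ be admissible. Since $1\otimes D$ is a selfadjoint subalgebra of $[\mathcal P\odot D]_B$, we have
$$\psi(b\otimes d)=\varphi(b)\pi(d)=\pi(d)\varphi(b),$$
where $\pi$ is a $*$-homomorphism and $\varphi$ is admissible for $\mathcal P$. Write $\varphi=\theta\Phi$. The ranges of $\theta$ and $\pi$ commute, and $\psi=(\theta\times\pi)(\Phi\otimes\mathrm{id})$. This proves the claim.

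Theorem 2.3, applied with intermediate algebra $[B_0\odot D]_B$, now gives the isomorphism on $K_0$. For general $D$ use the split extension $0\to D\to D^+\to\mathbb C\to0$. For $K_1$ replace $D$ by $SD$. ∎

## 3. Flatness in $K$-theory

Tensoring with a nuclear algebra preserves inclusions. Here we study the corresponding property of $K$-groups and relate it to $(*)$.

**Definition 3.1.** For an inclusion of $C^*$-algebras $B_0\subseteq B$, put
$$J(B_0,B;D)=\ker\big(B_0\otimes_{\max}D\to B\otimes_{\max}D\big).$$
We call $D$ *$K$-flat* if $K_*(J(B_0,B;D))=0$ for every inclusion.

It suffices to test separable inclusions, since $J(B_0,B;D)$ is the inductive limit of the algebras $J(B_0\cap B',B';D)$ over separable $B'\subseteq B$. If $D$ is nuclear then $J=0$. If $D$ is $K$-flat then so is $SD\otimes\mathcal K$.

**Proposition 3.2.** *For each inclusion $B_0\subseteq B$ of separable $C^*$-algebras there is a separable $C^*$-algebra $W$ such that, for every $D$:*

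1. $K_*(W\otimes_{\max}D)\cong K_*(J(B_0,B;D))$;
2. *the map $K_*(W\otimes_{\max}D)\to K_*(W\otimes_\nu D)$ is zero.*

*Proof.* Put $Y=\{f\in CB:f(1)\in B_0\}$ and $Y_0=CB_0\subseteq Y$. By exactness, $Y\otimes_{\max}D$ embeds in $C(B\otimes_{\max}D)\oplus(B_0\otimes_{\max}D)$. This embedding identifies $[Y_0\odot D]_Y$ with the mapping cone of the surjection
$$B_0\otimes_{\max}D\longrightarrow[B_0\odot D]_B .$$
So $[Y_0\odot D]_Y$ has the $K$-theory of $J(B_0,B;D)$.

Let $\Phi:Y^+\to U$ be universal for the subalgebra $Y_0^+$. The canonical character of $Y^+$ is admissible, so it induces a character of $U$. Let $W$ be its kernel. Then $\Phi$ restricts to a $*$-homomorphism $Y_0\to W$. By Corollary 2.4 and split exactness,
$$[Y_0\odot D]_Y\longrightarrow W\otimes_{\max}D$$
is an isomorphism on $K$-theory. This proves (1).

The composite of this map with the quotient map onto $W\otimes_\nu D$ factors through $Y_0\otimes_\nu D$, which is contractible. This proves (2). ∎

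**Corollary 3.3.** *If $K_*(B\otimes_{\max}D)\to K_*(B\otimes_\nu D)$ is injective for all separable $B$, then $D$ is $K$-flat.* ∎

**Proposition 3.4.** *If $A$ is $E$-equivalent to a separable nuclear $C^*$-algebra, then $K_*(B\otimes_{\max}A)\to K_*(B\otimes_\nu A)$ is bijective for every $B$.*

*Proof.* Fix $B\subseteq\mathcal B(H)$. We first check that $B\otimes_\nu-$ is exact. Let $I\subseteq D$ be an ideal with approximate unit $(u_\lambda)$. If $z\in B\otimes_\nu D$ vanishes in $B\otimes_\nu(D/I)$, then $z\in\mathcal B(H)\otimes_{\max}I$. Hence $z=\lim z(1\otimes u_\lambda)$ lies in $B\otimes_\nu I$.

By the $3\times3$ lemma, the functor $J(B,\mathcal B(H);-)$ is exact. Its $K$-theory is therefore half-exact, and it is clearly stable and homotopy invariant. It vanishes on nuclear algebras, so it vanishes on $A$ by Theorem 1.6. ∎

The next section needs flatness for non-selfadjoint subalgebras.

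**Proposition 3.5.** *Let $D$ be $K$-flat, let $B\subseteq B'$ be $C^*$-algebras, and let $\mathcal P$ be any closed subalgebra of $B$. Then*
$$[\mathcal P\odot D]_B\longrightarrow[\mathcal P\odot D]_{B'}$$
*induces an isomorphism on $K_*$.*

*Proof.* By split exactness we may adjoin a common unit to $\mathcal P$, $B$ and $B'$. Let $\Phi:B'\to U'$ be universal for $\mathcal P$, and let $U\subseteq U'$ be generated by $\Phi(B)$.

An admissible map $B\to\mathcal B(H)$ extends to $B'$ by Arveson's theorem, and the extension is still admissible. Hence $\Phi|_B:B\to U$ is universal for $\mathcal P\subseteq B$. Two applications of Corollary 2.4 identify the map in question with
$$K_*(U\otimes_{\max}D)\longrightarrow K_*([U\odot D]_{U'}).$$
This is an isomorphism because $D$ is $K$-flat. ∎

## 4. Deforming a tuple

In this section we improve an inequality in the norm $\nu$ to an inequality in the maximal norm, at the cost of a homotopy.

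A *polynomial over* a unital $C^*$-algebra $B$ is a finite sum $t=\sum_wt_w\otimes w$. Here $t_w\in B$, and $w$ runs over the words in the letters $1,\dots,q$, including the empty word $\emptyset$. For a tuple $y=(y_1,\dots,y_q)$ in an algebra $D$, let $w(y)$ be the corresponding product. Put
$$t(y)=\sum_wt_w\otimes w(y)\in B\odot D^+ .$$
No adjoints occur, so this expression is compatible with similarities of $y$.

Let $F(B)$ be the universal unital $C^*$-algebra generated by a unital copy of $B$ and a contraction $v$.

**Lemma 4.1.** *Let $B$ and $C$ be unital $C^*$-algebras and let $z\in B\odot C$. Suppose that $1-(v\otimes1)z$ is invertible in $F(B)\otimes_{\max}C$. Then there is $e\gg0$ in $C$ such that*
$$1\otimes e-z^*(1\otimes e)z\gg0\quad\text{in }B\otimes_{\max}C .$$

*Proof.* As $e$ runs over the positive elements of $C$, the displayed expressions form a convex cone. If one of them is positive and invertible, so is the corresponding $e$.

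Otherwise Lemma 1.7 gives a representation of $B\otimes_{\max}C$ with a unit vector $\zeta$ such that $\|c\zeta\|\le\|cz\zeta\|$ for all $c\in C$. Define a contraction $V$ by $V(cz\zeta)=c\zeta$ on the closure of $Cz\zeta$, and by zero on the orthogonal complement. Both $V$ and $V^*$ commute with $C$. Sending $v$ to $V$ therefore gives a representation of $F(B)\otimes_{\max}C$. In it, $1-(v\otimes1)z$ annihilates $\zeta$, which is a contradiction. ∎

We also need a second linearization. Fix $L\ge1$ and let $\Omega$ be the set of words of length less than $L$. Let $g_w$, for $1\le|w|\le L$, and $c$ be elements of an algebra $G$. Using matrix units $\epsilon_{w,w'}$, define
$$\Lambda_j(g,c)=\sum_{w\in\Omega}g_{jw}\,\epsilon_{\emptyset,w}-\sum_{w:\,jw\in\Omega}c\,\epsilon_{jw,w}\ \in M_\Omega(G).$$

**Lemma 4.2.** *Let $y$ be a $q$-tuple in an algebra $G'$. Over any unital algebra containing $G\odot G'$, the matrix $1+\sum_j\Lambda_j(g,c)\otimes y_j$ is invertible if and only if*
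$$1+\sum_{1\le|w|\le L}g_wc^{|w|-1}\otimes w(y)$$
*is invertible.*

*Proof.* The block indexed by the nonempty words is unipotent. The corresponding rows give the equations $\eta_{jw}=(c\otimes y_j)\eta_w$, whose solution is $\eta_w=(c^{|w|}\otimes w(y))\eta_\emptyset$. Substituting into the row $\emptyset$ shows that the displayed element is the Schur complement of that block. ∎

**Theorem 4.3.** *Let $A$ be $K$-flat, and let $x$ be a $q$-tuple in $D=SA\otimes\mathcal K$. Let $t$ be a polynomial over $B$ and $r$ a polynomial over $\mathbb C^m$. Suppose that*
$$\|t(x)\|_\nu<1\qquad\text{and}\qquad\|r(x)\|<1 .$$
*Then there is a continuous path $y(s)$, $0\le s\le1$, of $q$-tuples in $D$ such that*
$$y(0)=x,\qquad\|r(y(s))\|<1\ \text{ for all }s,\qquad\|t(y(1))\|_{\max}<1 .$$

*Proof.* Replacing $B$ by $B\oplus\mathbb C^m$ and $t$ by $t\oplus r$, we may assume that $r$ is a direct summand of $t$. Put $F=F(B)$. A faithful unital representation of $F$, together with the quotient map $F\to F(\mathbb C^m)$, gives an inclusion
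$$F\subseteq F'=\mathcal B(H)\oplus F(\mathbb C^m).$$

The algebra $D$ is an ideal in $\widehat D=CA\otimes\mathcal K$. The $*$-homomorphisms $\rho_s:D\to\widehat D$ given by $(\rho_sd)(\lambda)=d(s\lambda)$ join zero to the inclusion. By our two hypotheses,
$$\|(v\otimes1)\,t(\rho_sx)\|<1\quad\text{in }F'\otimes_{\max}\widehat D^+ .$$
So the polynomial $f=1-vt$ over $F$ has $f(\rho_sx)$ invertible in that algebra for every $s$. Taking $s=0$ shows that its constant term $f_\emptyset$ is invertible.

*Step 1. Encoding $x$ as a $K_1$-class.* Put $g=f_\emptyset^{-1}f$ and
$$X_j=\Lambda_j(g,1)\in M_\Omega(F),\qquad\ell(y)=1+\sum_jX_j\otimes y_j .$$
By Lemma 4.2, $\ell(y)$ is invertible exactly when $f(y)$ is. This holds whether maximal tensor products are formed with $F$ or with $F'$.

Let $\mathcal P$ be the closed algebra generated by $X_1,\dots,X_q$, with no unit or adjoints added. Put
$$R=[\mathcal P\odot D]_{M_\Omega(F)},\qquad R'=[\mathcal P\odot D]_{M_\Omega(F')},\qquad\widehat R=[\mathcal P\odot\widehat D]_{M_\Omega(F')}.$$

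The path $\ell(\rho_sx)$ lies in $1+\widehat R$ and starts at $1$. It consists of invertible elements of $M_\Omega(F')\otimes_{\max}\widehat D^+$. The set of $s$ for which the inverse lies in the closed subalgebra $\widehat R+\mathbb C1$ is open and closed, so it is all of $[0,1]$. Since $R'$ is an ideal in $\widehat R$,
$$\ell(x)^{-1}=1-(\ell(x)-1)\ell(x)^{-1}\in1+R' .$$
Thus $\ell(x)$ defines a class in $K_1(R')$.

*Step 2. Lifting the class.* By Proposition 3.5, $K_1(R)\to K_1(R')$ is onto. So for some $n$ there is a path of invertibles in $1+M_n(R')$ from $\ell(x\oplus0)$ to the image of an invertible element of $1+M_n(R)$. By density and piecewise linear interpolation, we may take the path to be
$$u(s)=1+\sum_{1\le|w|\le L'}w(X)\otimes d_w(s),$$
where the functions $d_w:[0,1]\to M_n(D)$ are continuous and:

- $d_j(0)=x_j\oplus0$ for each letter $j$, and $d_w(0)=0$ for $|w|>1$;
- $u(s)$ is invertible in $1+M_n(R')$ for every $s$;
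- $u(1)$ is invertible in $1+M_n(R)$.

Choose $c$ far enough along an approximate unit of $M_n(D)$ that these properties persist when each $d_w(s)$ is replaced by $d_w(s)c^{|w|-1}$.

Now apply Lemma 4.2 with the roles of the two tensor factors exchanged. The tuples
$$a_j(s)=\Lambda_j(d(s),c)$$
lie in a matrix algebra $M$ over $D$. The element $\ell(a(s))$ is invertible in $M_\Omega(F')\otimes_{\max}M^+$ for all $s$, and $\ell(a(1))$ is invertible in $M_\Omega(F)\otimes_{\max}M^+$.

Precede this path by $\Lambda(d(0),\lambda c)$ for $0\le\lambda\le1$. Along that segment the Schur complement is constantly $\ell(x\oplus0)$. After reparametrizing, we may therefore assume that $a(0)=x\oplus0$.

*Step 3. Recovering the norm estimates.* By Step 2, $f(a(s))$ is invertible in $F'\otimes_{\max}M^+$. Projecting to the second summand of $F'$ shows that $1-(v\otimes1)r(a(s))$ is invertible in $F(\mathbb C^m)\otimes_{\max}M^+$.

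Let $\mathcal E(s)$ be the set of $e\gg0$ in $M^+$ such that
$$1\otimes e-r(a(s))^*(1\otimes e)\,r(a(s))\gg0 .$$
It is convex, and it is nonempty by Lemma 4.1. Each of its elements lies in $\mathcal E(s')$ for all $s'$ near $s$. Also $1\in\mathcal E(0)$.

Since $f(a(1))$ is invertible in $F\otimes_{\max}M^+$, Lemma 4.1 also provides an element $e_1$ for $z=t(a(1))$. It belongs to $\mathcal E(1)$ because $r$ is a summand of $t$.

A partition of unity now gives a continuous choice $e(s)\in\mathcal E(s)$ with $e(0)=1$ and $e(1)=e_1$. The tuples
$$b(s)=e(s)^{1/2}a(s)e(s)^{-1/2}$$
lie in $M$. They satisfy $b(0)=x\oplus0$, $\|r(b(s))\|<1$ and $\|t(b(1))\|_{\max}<1$.

Finally, $D$ is stable. So there is a $*$-homomorphism $\theta:M\to D$ such that $d\mapsto\theta(d\oplus0)$ is homotopic to the identity. Apply this homotopy to $x$, and then follow the path $\theta(b(s))$. Since $*$-homomorphisms do not increase the norms involved, this is the required path. ∎

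## 5. Building the nuclear algebra

We now write $D=SA\otimes\mathcal K$ as an inductive limit and deform the connecting maps.

Choose selfadjoint contractions $x_1,x_2,\dots$ which generate $D$. List as $p_1,p_2,\dots$ all noncommutative polynomials in countably many variables with coefficients in $\mathbb Q[i]$ and no constant term. Let $D_k$ be the universal $C^*$-algebra generated by selfadjoint contractions $\xi_1,\xi_2,\dots$ subject to
$$\|p_n(\xi)\|\le\|p_n(x)\|+1/k\qquad(n\le k).$$
The canonical surjections $D_1\to D_2\to\cdots$ have limit $D$. This is the kind of system constructed in [2].

**Lemma 5.1.** *If $t$ is a polynomial over $B$ with no constant term, then for every $k$,*
$$\|t(x)\|_{B\otimes_\nu D}\le\|t(\xi)\|_{B\otimes_{\min}D_k}.$$

*Proof.* Suppose that $t,p_1,\dots,p_k$ involve only the first $q$ variables. By Theorem 1.4, $CA\otimes\mathcal K$ is a limit of projective algebras. In a sufficiently late term $Q$ we can find selfadjoint contractions $z_1,\dots,z_q$ such that
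$$\|p_n(z)\|<\|p_n(x)\|+1/k\qquad(n\le k)$$
and whose images $z'_j$ in $CA\otimes\mathcal K$ are as close to the $x_j$ as we wish.

Sending $\xi_j$ to $z_j$ for $j\le q$, and the other generators to zero, defines a $*$-homomorphism $D_k\to Q$. By Theorem 1.2,
$$\|t(z')\|_\nu\le\|t(z)\|_\nu=\|t(z)\|_{\min}\le\|t(\xi)\|_{\min}.$$
Now let $z'$ tend to $x$. Since $D$ is an ideal in $CA\otimes\mathcal K$, the norm $\nu$ restricts to the norm $\nu$ on $B\odot D$. ∎

**Proposition 5.2.** *Suppose that $A$ is $K$-flat. Given $k$, a finite set $\mathcal F\subseteq D_k$ and $\varepsilon>0$, there are $l>k$ and a $*$-homomorphism $\psi:D_k\to D_l$, homotopic to the canonical map, such that*
$$\Big\|\sum_{f\in\mathcal F}c_f\otimes\psi(f)\Big\|_{\max}\le\Big\|\sum_{f\in\mathcal F}c_f\otimes f\Big\|_{\min}+\varepsilon\max_f\|c_f\|$$
*for every $C^*$-algebra $C$ and all $c_f\in C$.*

*Proof.* The words in the generators span a dense subspace of $D_k$. So it is enough to prove the inequality for sums $\sum_{w\in\Theta}c_w\otimes w(\xi)$, where $\Theta$ is a fixed finite set of nonempty words. Choose $q$ so that $\Theta$ and $p_1,\dots,p_k$ involve only the first $q$ variables. Let $\delta>0$.

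Consider all families $(c_w)_{w\in\Theta}$ in $\mathcal B(\ell^2)$ such that
$$\Big\|\sum_wc_w\otimes w(\xi)\Big\|_{\min}+\delta\max_w\|c_w\|\le1 .\tag{$\dagger$}$$
Let $t_w$ be the direct sum of the $c_w$ over all these families. Let $B$ be the unital $C^*$-algebra generated by the $t_w$, and put $t=\sum_wt_w\otimes w$.

The first term of $(\dagger)$ is at most $|\Theta|\max_w\|c_w\|$. Hence it is at most $(1+\delta/|\Theta|)^{-1}$. The same bound holds for $\|t(\xi)\|_{\min}$, so $\|t(x)\|_\nu<1$ by Lemma 5.1.

For $0<\tau<1$, let $r(y)$ be the direct sum of the scalar polynomials
$$\frac{1\pm i\tau y_j}{1+\tau^2},\qquad\frac{y_j}{1+\tau}\quad(j\le q),\qquad\frac{p_n(y)}{\|p_n(x)\|+1/(2k)}\quad(n\le k).$$
Then $\|r(x)\|<1$. Let $y(s)$ be the path given by Theorem 4.3.

The first two kinds of polynomial force $\|\operatorname{Im}y_j(s)\|\le\tau$ and $\|y_j(s)\|\le1+\tau$. Put $\beta(\lambda)=\max(-1,\min(1,\lambda))$ and
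$$y'_j(s)=\beta(\operatorname{Re}y_j(s)).$$
These are selfadjoint contractions with $y'_j(0)=x_j$ and $\|y'_j(s)-y_j(s)\|\le2\tau$. If $\tau$ was chosen small enough in terms of $t$, $\delta$, $k$ and $p_1,\dots,p_k$, then
$$\max_s\|p_n(y'(s))\|<\|p_n(x)\|+1/k\quad(n\le k),\qquad\|t(y'(1))\|_{\max}<1+\delta .$$

Lift each $y'_j$ to a path $z_j$ of selfadjoint contractions in $D_k$ with $z_j(0)=\xi_j$. To do so, lift $y'_j-x_j$ to a selfadjoint element of $C_0((0,1],D_k)$, add $\xi_j$, and apply $\beta$.

Both $C([0,1],-)$ and $B\otimes_{\max}-$ commute with inductive limits. So the strict inequalities above hold for the image of $z$ in some $D_l$ with $l>k$. We obtain a homotopy of $*$-homomorphisms $\psi_s:D_k\to D_l$ by sending $\xi_j$ to the image of $z_j(s)$ for $j\le q$, and to $\xi_j$ for $j>q$. Here $\psi_0$ is the canonical map. Put $\psi=\psi_1$.

Suppose that elements $c_w\in C$ satisfy $(\dagger)$. The unital $C^*$-algebra they generate in $C^+$ is separable, so it embeds unitally in $\mathcal B(\ell^2)$. Hence there is a $*$-homomorphism $B\to C^+$ with $t_w\mapsto c_w$, and
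$$\Big\|\sum_wc_w\otimes\psi(w(\xi))\Big\|_{\max}\le1+\delta .$$
By homogeneity, the required inequality holds for all families $(c_w)$ with $\delta(|\Theta|+1+\delta)$ in place of $\varepsilon$. Since $\delta$ was arbitrary, the proof is complete. ∎

**Theorem 5.3.** *For a separable $C^*$-algebra $A$ the following are equivalent.*

1. *$A$ is $E$-equivalent to a separable nuclear $C^*$-algebra.*
2. *$K_*(B\otimes_{\max}A)\to K_*(B\otimes_\nu A)$ is injective for every separable $B$.*
3. *$A$ is $K$-flat.*
4. *$SA\otimes\mathcal K$ is shape equivalent to a separable nuclear $C^*$-algebra.*

*These conditions hold whenever $(*)$ is injective for every separable $B$. If $A$ has the local lifting property, they are equivalent to that hypothesis.*

*Proof.* Proposition 3.4 shows that (1) implies (2), and Corollary 3.3 shows that (2) implies (3). Theorem 1.5 and Bott periodicity show that (4) implies (1). The last two assertions follow from $\min\le\nu$ and Theorem 1.2.

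Assume (3), and fix a dense sequence in each $D_k$. Apply Proposition 5.2 repeatedly to obtain integers $k_1<k_2<\cdots$ and maps $\psi_j:D_{k_j}\to D_{k_{j+1}}$. At stage $j$ take $\varepsilon=1/j$. Take $\mathcal F$ to contain, for each $m\le j$, the images under $\psi_{j-1}\cdots\psi_m$ of the first $j$ terms of the dense sequence in $D_{k_m}$. Put
$$N=\varinjlim(D_{k_j},\psi_j).$$
By Theorem 1.5, $N$ is shape equivalent to $D$. It remains to show that $N$ is nuclear.

Let $B\subseteq\mathcal B(H)$. Consider a finite sum $z_m=\sum_nb_n\otimes f_n$, where $b_n\in B$ and the $f_n$ belong to the dense sequence in $D_{k_m}$. Let $z_j\in B\odot D_{k_j}$ and $z\in B\odot N$ be its images. For all large $j$,
$$\|z_{j+1}\|_{B\otimes_{\max}D_{k_{j+1}}}\le\|z_j\|_{\min}+\frac1j\sum_n\|b_n\|\le\|z_j\|_{\mathcal B(H)\otimes_{\max}D_{k_j}}+\frac1j\sum_n\|b_n\| .$$
Passing to the limit gives
$$\|z\|_{B\otimes_{\max}N}\le\|z\|_{\mathcal B(H)\otimes_{\max}N}.$$
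Such elements $z$ are dense in $B\otimes_{\max}N$. Hence $\nu=\max$ on $B\odot N$, and $N$ is nuclear by Theorem 1.3. ∎

## 6. Obstructions to the UCT

We return to the Kasparov groups. The first result completes the converse to Skandalis' theorem.

**Theorem 6.1.** *A separable $C^*$-algebra $A$ is $KK$-equivalent to a separable nuclear $C^*$-algebra if and only if both of the following hold:*

(a) *$K_*(B\otimes_{\max}A)\to K_*(B\otimes_{\min}A)$ is injective for every separable $B$;*

(b) *$KK(A,-)$ is half-exact on separable $C^*$-algebras.*

*Proof.* Necessity is Skandalis' theorem [22]. Conversely, (a) and Theorem 5.3 give a separable nuclear $N$ and mutually inverse classes in $E(A,N)$ and $E(N,A)$. By (b) and Theorem 1.6, the comparison map $KK\to E$ is bijective whenever the first variable is $A$ or $N$. So the two classes lift to $KK$, and the lifts are mutually inverse. ∎

**Corollary 6.2.** *The following statements are equivalent.*

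1. *Every separable nuclear $C^*$-algebra satisfies the UCT.*
2. *A separable $C^*$-algebra satisfies the UCT if and only if it satisfies* (a) *and* (b).
3. *Every separable $C^*$-algebra satisfying* (a) *is $E$-equivalent to a commutative one.*

*Proof.* The UCT class consists of the algebras $KK$-equivalent to commutative ones. So (1) implies (2) by Theorem 6.1, and (1) implies (3) by Theorem 5.3. Nuclear algebras satisfy (a) and (b), and $E$-equivalent nuclear algebras are $KK$-equivalent. So each of (2) and (3) implies (1). ∎

The same reduction applies to the fine structure.

**Corollary 6.3.** *If $A$ satisfies* (a) *and* (b), *there is a separable nuclear $N$ with isomorphisms of topological groups*
$$KK_*(A,B)\cong KK_*(N,B),$$
*natural in separable $B$. In particular $Z_*(A,B)\cong Z_*(N,B)$. If the $\operatorname{Pext}$ formula for the closure of zero fails for $(A,B)$, then it fails for $(N,B)$.*

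*Proof.* Take the $KK$-equivalence of Theorem 6.1. It identifies $K_*(A)$ with $K_*(N)$. It induces homeomorphisms of Kasparov groups because the Kasparov product is continuous [9, Theorem 3.5]. ∎

When an algebra is not nuclear in $E$-theory, Skandalis' obstruction is present in a strong form.

**Corollary 6.4.** *Suppose that $A$ is not $E$-equivalent to a separable nuclear $C^*$-algebra. Then there is a separable $C^*$-algebra $W$ such that:*

1. *$K_*(W\otimes N)=0$ for every nuclear $N$, and in particular $K_*(W)=0$;*
2. *$K_*(W\otimes_{\max}A)\neq0$;*
3. *the map $K_*(W\otimes_{\max}A)\to K_*(W\otimes_{\min}A)$ is zero.*

*Consequently, every separable $C^*$-algebra which satisfies the Künneth formula for all maximal tensor products is $E$-equivalent to a nuclear one.*

*Proof.* By Theorem 5.3, $A$ is not $K$-flat. So $K_*(J(B_0,B;A))\neq0$ for some separable inclusion $B_0\subseteq B$. Take $W$ from Proposition 3.2. The Künneth formula would force $K_*(W\otimes_{\max}A)=0$, which gives the last assertion. ∎

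Our last application assumes less than the conclusion of Cuntz's theorem on $K$-amenable groups [7].

**Corollary 6.5.** *Let $G$ be a countable group. Suppose that $K_*(C\rtimes_{\max}G)\to K_*(C\rtimes_rG)$ is injective for every separable $G$-algebra $C$. Then $A\rtimes_{\max}G$ is $E$-equivalent to a nuclear $C^*$-algebra for every separable nuclear $G$-algebra $A$.*

*Proof.* Give a separable algebra $B$ the trivial action. The regular representation of $(B\otimes A)\rtimes_{\max}G$ is the composite
$$B\otimes_{\max}(A\rtimes_{\max}G)\longrightarrow B\otimes_{\min}(A\rtimes_{\max}G)\longrightarrow B\otimes_{\min}(A\rtimes_rG).$$
The composite is injective on $K$-theory, so the first map is too. Now apply Theorem 5.3. ∎
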